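\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title{Pinned distances of small planar sets: beyond four fifths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{28A78, 28A80, 68Q30}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\DeclareMathOperator{\Dim}{Dim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\KK}{\mathsf{K}}
\newcommand{\II}{\mathsf{I}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\begin{abstract}
We prove that every analytic set $E\subseteq\R^2$ of Hausdorff dimension $0<d\leq 1$ satisfies
\[
\sup_{x\in E}\dim_H(\Delta_x E)\geq d\left(1-\frac{\beta}{2-d+\beta(1+d)}\right),\qquad \beta=0.3144\ldots
\]
The factor multiplying $d$ increases from $0.8069\ldots$ at $d=1$ to $0.8641\ldots$ as $d\to0$. The best factor previously known was $3/4$. A refinement involving the packing dimension strictly improves a theorem of Fiedler and Stull whenever $d<1$ and $\dim_P(E)>d$. The same argument improves the pinned bounds of Iosevich and Yavicoli for sets of dimension greater than one.
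\end{abstract}

\maketitle

\section{Introduction}

For $E\subseteq\R^2$ and $x\in\R^2$, the set of distances of $E$ pinned at $x$ is
\[
\Delta_xE=\{|x-y| : y\in E\}.
\]
Falconer conjectured that a compact planar set of Hausdorff dimension greater than one determines a set of distances of positive measure. A proof was recently released by OpenAI \cite{OAI1}; see also \cite{ILLLR}. That theorem concerns unpinned distances above the critical dimension. For pinned distances one hopes that every nonempty analytic set satisfies
\begin{equation}\label{eq:conj}
\sup_{x\in E}\dim_H(\Delta_xE)=\min\{\dim_H(E),1\}.
\end{equation}
This holds when $\dim_H(E)>5/4$ \cite{GIOW}, when $\dim_H(E)=\dim_P(E)$ (see \cite{SW}), and when $E$ carries a spread-out measure \cite{CSWZ}. To our knowledge it is open in general, and we do not settle it here.

Our main subject is the range $d:=\dim_H(E)\leq1$. Write $D=\dim_P(E)$. After work of Shmerkin and Wang \cite{SW} and of Du, Ou, Ren and Zhang \cite{DORZ}, Fiedler and Stull \cite{FS} proved a bound which can be written as
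\begin{equation}\label{eq:FS}
\sup_{x\in E}\dim_H(\Delta_xE)\geq d\left(1-\frac{\gamma_0}{1+\gamma_0d}\right),
\qquad \gamma_0=\frac{(\alpha-d)(D-d)}{\alpha D-d^2},
\end{equation}
where $\alpha=\min\{1+d,D\}$. With no assumption on $D$, the record is due to Cholak, Cs\"ornyei, N.~Lutz, P.~Lutz, Mayordomo and Stull \cite{CCLLMS}:
\begin{equation}\label{eq:34}
\sup_{x\in E}\dim_H(\Delta_xE)\geq \tfrac34\,d.
\end{equation}

We improve both estimates. With $\mathrm e$ the base of the natural logarithm, put
\[
\kappa=\frac{10-3\mathrm e}{24-7\mathrm e}=0.3711\ldots,\qquad
\beta=\frac{1-\kappa}{2}=0.3144\ldots
\]

\begin{thm}\label{thm:main}
Let $E\subseteq\R^2$ be analytic, with $d=\dim_H(E)\in(0,1]$ and $D=\dim_P(E)$. Then
\[
\sup_{x\in E}\dim_H(\Delta_xE)\geq B(d,D):=d\left(1-\frac{\gamma}{2-d+\gamma d}\right),
\]
where
\[
\gamma=\min\left\{\frac{\lambda}{2+\lambda},\frac{\beta\lambda}{\beta+\lambda}\right\},
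\qquad \lambda=\min\left\{\frac Dd-1,\;2-d\right\}.
\]
\end{thm}

The bound decreases as $\lambda$ increases, so the value $\lambda=2-d$ gives an estimate free of $D$.

\begin{cor}\label{cor:main}
Let $E\subseteq\R^2$ be analytic, with $d=\dim_H(E)\in(0,1]$. Then
\[
\sup_{x\in E}\dim_H(\Delta_xE)\geq d\left(1-\frac{\beta}{2-d+\beta(1+d)}\right)>0.8069\,d.
\]
\end{cor}

The table shows the three bounds which do not involve $D$, divided by $d$ and rounded down.
\begin{center}
\begin{tabular}{l|ccccc}
$d$ & $\to0$ & $1/4$ & $1/2$ & $3/4$ & $1$\\ \hline
\eqref{eq:FS} with $D=2$ & $0$ & $.391$ & $.571$ & $.677$ & $.750$\\
\eqref{eq:34} & $.750$ & $.750$ & $.750$ & $.750$ & $.750$\\
Corollary \ref{cor:main} & $.864$ & $.853$ & $.840$ & $.825$ & $.806$
\end{tabular}
\end{center}

Theorem \ref{thm:main} implies \eqref{eq:FS} for every value of $D$, because $\gamma\leq\gamma_0$. Indeed, if $D\leq1+d$ then $\gamma_0=\frac{D-d}{D+d}\geq\frac{\lambda}{2+\lambda}$, and otherwise $\gamma_0\geq\frac1{1+2d}>\beta$. The improvement is strict whenever $d<1$ and $D>d$. It is also strict when $d=1$ and $D>1/(1-\beta)=1.458\ldots$. When $D=d$, both bounds equal $d$.

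The proof is effective: we bound the Kolmogorov complexity of a single distance $|x-y|$. If this distance says little about $y$, then many points resembling $y$ lie on one circle about $x$. The perpendicular bisector of any two of them passes through $x$, and so reveals information about $x$. This is the mechanism of Stull \cite{Stull} and of \cite{FS}, where the direction of the bisector is controlled at the precisions at which it agrees with the direction of $y-x$. At finer precisions, its angle is the average of the angles of the two points. Solymosi and T\'oth \cite{ST} observed, for finite sets, that such averages must take many values, and Katz and Tardos \cite{KT} proved the estimate behind the exponent $\kappa$. The limiting factor $0.8641\ldots$ in Corollary \ref{cor:main} is their exponent for the pinned Erd\H{o}s problem; see \cite{OAI2} for recent progress on that problem.

The closest earlier work is that of Iosevich and Yavicoli \cite{IY}. For sets of dimension greater than one, they already combine the Katz--Tardos estimate with the Furstenberg set theorem of Ren and Wang \cite{RW} to count bisectors. We add two things. The first is Proposition \ref{prop:growth}(a), an inequality which expresses this combination for arbitrary complexity functions, including those of low-dimensional points. The second is the induction over precisions in Theorem \ref{thm:eff}. It keeps track of the complexity of $y$ along with that of the distance, so that gains on some intervals pay for losses on others.

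\subsection{Sets of dimension greater than one}
For $1<d\leq3/2$, it is shown in \cite{IY} that
\[
\dim_H(\Delta_xE)\geq 1-\frac{(1-q_*)(3-2d)}{1-(8q_*-6)(d-1)},\qquad q_*=0.7813\ldots,
\]
for all $x$ outside a set of Hausdorff dimension at most one. Our effective theorem gives a larger bound for every $1<d<3/2$.

\begin{thm}\label{thm:large}
Let $E\subseteq\R^2$ be analytic, with $d=\dim_H(E)\in(1,3/2]$. Then, for all $x\in\R^2$ outside a set of Hausdorff dimension at most one,
\[
\dim_H(\Delta_xE)\geq1-\frac{\beta}{1+2\beta}(3-2d)>0.8069.
\]
\end{thm}

For the same size of exceptional set, Liu's bound $\min\{d-\frac13,1\}$ \cite{Liu} is stronger once $d$ exceeds about $1.23$.

\section{Preliminaries}

\subsection{Complexity and effective dimension}
Logarithms are in base two. We write $K^A(a\mid b)$ for the prefix-free complexity of $a$ given $b$, relative to an oracle $A$. We use the following standard facts \cite{LV} about strings of length $O(n)$.
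\begin{itemize}
\item \emph{Symmetry of information.} We have
\[
K^A(a,b\mid c)=K^A(a\mid c)+K^A(b\mid a,c)+O(\log n).
\]
\item \emph{Counting.} We have $\sum_a2^{-K^A(a\mid b)}\leq1$. In particular, at most $2^m$ strings $a$ satisfy $K^A(a\mid b)\leq m$.
\item \emph{Enumeration.} The relation $K^A(a\mid b)\leq m$ is computably enumerable relative to $A$. If a set $\Omega$ can be enumerated relative to $A$ from $b$ and $l=O(n)$ further bits, then $K^A(a\mid b)\leq\log|\Omega|+l+O(\log n)$ for each $a\in\Omega$.
\end{itemize}
For $z\in\R^m$, let $Q_n(z)$ be the dyadic cube of side $2^{-n}$ containing $z$. Put $K^A_n(z)=K^A(Q_n(z))$ and
\[
\dim^A(z)=\liminf_{n\to\infty}\frac{K_n^A(z)}n,\qquad
\Dim^A(z)=\limsup_{n\to\infty}\frac{K_n^A(z)}n.
\]
A superscript $A,x$ means that the binary expansion of $x$ is added to the oracle.

\subsection{The point-to-set principle}\label{ssec:pts}
We need two links with classical dimension. First, every $E\subseteq\R^m$ has a \emph{packing oracle}, that is, an $A$ such that $\Dim^A(z)\leq\dim_P(E)$ for all $z\in E$ \cite{LL}.

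Second, a compact set $Y$ is \emph{effectively compact} relative to $A$ if its finite covers by rational open balls can be enumerated relative to $A$. Every compact set has such an oracle, and then $\dim_H(Y)=\sup_{y\in Y}\dim^A(y)$ \cite{Hit}. In this case $\Delta_xY$ is effectively compact relative to $(A,x)$; see \cite{Stull}. Hence
\begin{equation}\label{eq:pts}
\dim_H(\Delta_xY)\geq\dim^{A,x}(|x-y|)\qquad(x\in\R^2,\ y\in Y).
\end{equation}
Both properties of $A$ persist when $A$ is joined with another oracle.

\subsection{Normalized complexity}
We remove error terms by passing to a limit, much as with the profiles in \cite{IY}. Fix an oracle $A$ and a nonprincipal ultrafilter $\mathcal U$ on $\N$. A statement holds \emph{for most $n$} if it holds on a set belonging to $\mathcal U$. An \emph{object} is a sequence $a=(a^{(n)})$ of strings of length $O(n)$. For objects $a,b,c$ define
\[
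\KK(a\mid b)=\lim_{\mathcal U}\frac{K^A(a^{(n)}\mid b^{(n)})}{n},\qquad
\II(a:b\mid c)=\KK(a\mid c)-\KK(a\mid b,c).
\]
Conditioning does not increase $\KK$, and the chain rule
\[
\KK(a,b\mid c)=\KK(a\mid c)+\KK(b\mid a,c)
\]
holds exactly. So $\KK$ and $\II$ obey the basic rules for Shannon entropy and mutual information. In particular $\II$ is nonnegative and symmetric. We say that $b$ \emph{determines} $a$ if $\KK(a\mid b)=0$. If $(b,c)$ determines $a$, then $\II(a:w\mid c)\leq\II(b:w\mid c)$ for every object $w$.

By a \emph{point} of $\R^m$ we shall also mean a bounded sequence $z=(z^{(n)})$ in $\R^m$; ordinary points are constant sequences. For $u\geq0$, let $z_u$ be the object whose $n$th term is $Q_{\lfloor un\rfloor}(z^{(n)})$, and let $[z]_u$ be the lower left corner of this cube. We usually omit the superscript $(n)$. We have $\KK(z_0)=0$, and for $u\leq v$,
\begin{equation}\label{eq:lip}
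0\leq\KK(z_v\mid c)-\KK(z_u\mid c)=\KK(z_v\mid z_u,c)\leq m(v-u).
\end{equation}
Consequently all the complexities below are continuous in their precision parameters. For $a_0\leq\dots\leq a_k$, the chain rule gives
\begin{equation}\label{eq:add}
\II(z_{a_k}:w\mid z_{a_0})=\sum_{j<k}\II(z_{a_{j+1}}:w\mid z_{a_j}).
\end{equation}

\subsection{Two combinatorial theorems}
A nonempty family $\mathcal P$ of dyadic $\delta$-squares is a \emph{$(\delta,s,C)$-set} if each dyadic square of side $\Delta\in[\delta,1]$ contains at most $C\Delta^s|\mathcal P|$ of its members. A \emph{dyadic $\delta$-tube} is the union of the lines $\xi_2=a\xi_1+b$ as $(a,b)$ ranges over a dyadic $\delta$-square in $[-1,1)\times\R$. When counting tubes, or speaking of $(\delta,s,C)$-sets of tubes, we identify each tube with that square.

\begin{thm}[Ren and Wang {\cite[Theorem 4.1]{RW}}]\label{thm:RW}
For $s\in(0,1]$, $\tau\in(0,2]$ and $\ve>0$ there is $\eta>0$ such that the following holds for all small dyadic $\delta$. Let $\mathcal P$ be a $(\delta,\tau,\delta^{-\eta})$-set of squares in $[0,1)^2$. For each $Q\in\mathcal P$, let $\mathcal T(Q)$ be a $(\delta,s,\delta^{-\eta})$-set of $M$ dyadic $\delta$-tubes meeting $Q$. Then
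\[
\Big|\bigcup_{Q\in\mathcal P}\mathcal T(Q)\Big|\geq M\delta^{-\min\{\tau,\frac{s+\tau}2,1\}+\ve}.
\]
\end{thm}

\begin{thm}[Katz and Tardos {\cite[Corollary 5]{KT}}]\label{thm:KT}
For each $\kappa'\in(0,\kappa)$ there are $k\geq2$ and $C>0$ such that the following holds for all $N$. If the entries of a real $N\times k$ matrix $(a_{li})$ are all distinct, then the sums $a_{li}+a_{lj}$, with $l\leq N$ and $i<j\leq k$, take at least $N^{\kappa'}/C$ values.
\end{thm}

\section{Projection theorem}

Write $\omega_\vartheta=(\cos\vartheta,\sin\vartheta)$. Let $p$ be a point of $\R^2$ and $\vartheta$ a point of $\R$. We say that an object $w$ \emph{locates $p$ in direction $\vartheta$ on $[a,b]$} if $(w,p_a)$ determines both
\[
\vartheta_{b-a}\qquad\text{and}\qquad\langle p-[p]_a,\omega_\vartheta\rangle_b.
\]
Thus $w$ specifies a strip of width about $2^{-bn}$, inside the square $p_a$, which contains $p$. The property passes to subintervals $[a',b']$. This is because $[p]_{a'}-[p]_a$ has length $O(2^{-an})$, so $p_{a'}$ and $\vartheta_{b-a}$ give its inner product with $\omega_\vartheta$ to within $O(2^{-bn})$.

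In this section we bound from below the information that such a $w$ carries about $p$.

\begin{thm}\label{thm:proj}
Let $0<\sigma\leq1$. Suppose that $w$ locates $p$ in direction $\vartheta$ on $[a,b]$, and that $\KK(\vartheta_u\mid p_b)\geq\sigma u$ for $0\leq u\leq b-a$. Put $F(u)=\KK(p_u)-\sigma u$ and $F_*=\min_{[a,b]}F$. Then
\[
\II(p_b:w\mid p_a)\geq\sigma(b-a)-(F(a)-F_*)+\frac{1-\sigma}{2-\sigma}(F(b)-F_*).
\]
\end{thm}

\subsection{An effective Furstenberg estimate}
We first restate Theorem \ref{thm:RW} in terms of complexity. Cs\"ornyei and Stull \cite{CS} also convert incidence bounds into complexity bounds. The proof below uses the device of replacing a tuple by the set of all tuples of no greater complexities; see \cite{RSV}.

\begin{lem}\label{lem:RW}
Let $s\in(0,1]$ and $\tau\in[0,2]$. Suppose that $w$ locates $p$ in direction $\vartheta$ on $[a,b]$, and that
\[
\KK(p_{a+u}\mid p_a)\geq\tau u,\qquad\KK(\vartheta_u\mid p_b)\geq su\qquad(0\leq u\leq b-a).
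\]
Then $\II(p_b:w\mid p_a)\geq\min\{\tau,\frac{s+\tau}2,1\}(b-a)$.
\end{lem}

\begin{proof}
We may assume $\tau>0$ and $a<b$. Fix $\ve>0$, take $\eta$ from Theorem \ref{thm:RW}, and fix an integer $m>4/\eta$. For each $n$ put
\[
N=\lfloor bn\rfloor-\lfloor an\rfloor,\qquad \delta=2^{-N},\qquad J=\{\lfloor iN/m\rfloor:0\leq i\leq m\}.
\]
Rescale the square $p_a$ to $[0,1)^2$, so that $p_b$ becomes a dyadic $\delta$-square $Q$. Consider the line through the image of $p$ with normal $\omega_\vartheta$. If necessary, exchange the axes and tilt the line about that point by $O(\delta)$, so that its slope lies in $[-1,1)$. Let $T$ be the dyadic $\delta$-tube given by its parameters. Then $T$ meets $Q$, and $(w,p_a)$ determines $T$.

Denote by $Q^j$ and $T^j$ the dyadic ancestors of side $2^{-j}$. Write $K$ for complexity relative to $A$ and conditional on $p_a$, $N$ and the choice of axes. The tube $T^j$ gives $\vartheta$ modulo $\pi$ to within $O(2^{-j})$. Hence, for most $n$, the hypotheses give
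\begin{equation}\label{eq:frost}
K(Q^j)\geq\tau j-N/m,\qquad K(T^j\mid Q)\geq sj-N/m\qquad(j\in J).
\end{equation}

Let $\Omega$ be the set of pairs $(S,V)$, where $S\subseteq[0,1)^2$ is a dyadic $\delta$-square and $V$ is a dyadic $\delta$-tube meeting $S$, such that
\begin{gather*}
K(S)\leq K(Q),\qquad K(V)\leq K(T),\qquad K(V\mid S)\leq K(T\mid Q),\\
K(S\mid S^j)\leq K(Q\mid Q^j),\qquad K(V\mid S,V^j)\leq K(T\mid Q,T^j)\qquad(j\in J).
\end{gather*}
This set contains $(Q,T)$ and can be enumerated from $O(\log n)$ further bits. Therefore $|\Omega|\geq2n^{-C}2^{K(Q)+K(T\mid Q)}$ for large $n$, with $C$ independent of $n$.

At most $2^{K(Q)}$ squares occur in $\Omega$, each with at most $2^{K(T\mid Q)}$ tubes. Let $\mathcal P$ consist of the squares which occur with at least $M=\lceil n^{-C}2^{K(T\mid Q)}\rceil$ tubes. The other squares account for at most half of $\Omega$, so $|\mathcal P|\geq n^{-C}2^{K(Q)}$. For $S\in\mathcal P$, let $\mathcal T(S)$ consist of exactly $M$ of its tubes.

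Let $j\in J$. A dyadic square of side $2^{-j}$ contains at most
\[
2^{K(Q\mid Q^j)}\leq2^{-K(Q^j)+O(\log n)}|\mathcal P|
\]
members of $\mathcal P$. In the parameter plane, such a square contains at most
\[
2^{K(T\mid Q,T^j)}\leq2^{-K(T^j\mid Q)+O(\log n)}M
\]
members of $\mathcal T(S)$. The gaps in $J$ are at most $N/m+1$. So by \eqref{eq:frost}, for most $n$, the family $\mathcal P$ is a $(\delta,\tau,\delta^{-4/m})$-set and each $\mathcal T(S)$ is a $(\delta,s,\delta^{-4/m})$-set.

At most $2^{K(T)}$ tubes occur in $\Omega$. Theorem \ref{thm:RW} therefore yields
\[
K(T)-K(T\mid Q)\geq\left(\min\{\tau,\tfrac{s+\tau}2,1\}-\ve\right)N-O(\log n).
\]
After division by $n$, the left side tends along $\mathcal U$ to $\II(p_b:T\mid p_a)$, which is at most $\II(p_b:w\mid p_a)$. Now let $\ve\to0$.
\end{proof}

\subsection{Proof of the projection theorem}
We cut $[a,b]$ into intervals on which Lemma \ref{lem:RW} applies, in the manner of the multiscale decompositions in \cite{KS,SW}.

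\begin{proof}[Proof of Theorem \ref{thm:proj}]
Choose $0=\tau_0<\dots<\tau_k=2$ with gaps at most $\ve$, one of these numbers being $\sigma$. Let $a_j$ be the largest minimizer of $\KK(p_u)-\tau_ju$ on $[a,b]$. Then $a_0\leq\dots\leq a_k$, and $a_k=b$ by \eqref{eq:lip}. Put $l_j=a_{j+1}-a_j$. The minimizing properties of $a_j$ and $a_{j+1}$ give
\[
\KK(p_{a_j+u}\mid p_{a_j})\geq\tau_ju\quad(0\leq u\leq l_j),\qquad
F(a_{j+1})-F(a_j)\leq(\tau_j+\ve-\sigma)l_j.
\]
The function $\min\{\tau,\frac{\sigma+\tau}2,1\}$ equals $\tau$ on $[0,\sigma]$. By concavity, it is at least $\sigma+\frac{1-\sigma}{2-\sigma}(\tau-\sigma)$ on $[\sigma,2]$. Lemma \ref{lem:RW} thus gives
\[
\II(p_{a_{j+1}}:w\mid p_{a_j})\geq(\sigma-\ve)l_j+\chi_j\big(F(a_{j+1})-F(a_j)\big),
\]
where $\chi_j=1$ if $\tau_j<\sigma$, and $\chi_j=\frac{1-\sigma}{2-\sigma}$ otherwise. On $[a,a_0]$ the function $\KK(p_u)$ is constant, so $\sigma(a_0-a)+F(a_0)-F(a)=0$. Also $F(a_j)=F_*$ when $\tau_j=\sigma$. Sum using \eqref{eq:add} and let $\ve\to0$.
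\end{proof}

\section{Effective dimension of pinned distances}

Throughout this section $0<\sigma<1$ and $D\geq\sigma$. We fix an oracle $A$ and distinct ordinary points $x,y\in\R^2$. We write $y-x=\rho\,\omega_\theta$ with $\rho=|x-y|$, and assume the following.
\begin{itemize}
\item[(C1)] $\dim^A(x),\dim^A(y)\geq\sigma$ and $\Dim^A(x),\Dim^A(y)\leq D$.
\item[(C2)] $\dim^{A,x}(\theta)\geq\sigma$.
\item[(C3)] $K_n^{A,x}(y)\geq K^A_n(y)-o(n)$.
\end{itemize}
Choose $\mathcal U$ so that $K_n^{A,x}(\rho)/n$ tends to $\dim^{A,x}(\rho)$ along $\mathcal U$. Recall that the object $x_1$ is $x$ at precision $n$. For $u\in[0,1]$ put
\[
g(u)=\KK(y_u),\qquad\psi(u)=\KK(\theta_u\mid x_1),\qquad q(u)=\KK(\rho_u\mid x_1).
\]
An oracle for $x$ computes $x_1$, so the three conditions give
\begin{equation}\label{eq:hyp}
\KK(x_u),\,g(u)\in[\sigma u,Du],\qquad\sigma u\leq\psi(u)\leq u,\qquad\KK(y_u\mid x_1)=g(u).
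\end{equation}

For $0\leq t\leq r\leq1$ define $P(t,r)=\KK(\rho_r\mid x_1,y_t)$. The pair $(x_1,y_u)$ determines $\rho_u$ for each $u\leq1$. Hence the chain rule gives
\begin{align}
q(r)&\geq q(t)+P(t,r),\label{eq:qP}\\
P(t,r)&=g(r)-g(t)-\KK(y_r\mid x_1,\rho_r,y_t)=\II(y_r:(x_1,\rho_r)\mid y_t).\label{eq:P}
\end{align}
Relative to $(A,x)$, we can describe $y_1$ by describing $\rho_1$ and then describing $y_1$ given $(x_1,\rho_1)$. By (C3), this shows that $g(1)\leq\dim^{A,x}(\rho)+\KK(y_1\mid x_1,\rho_1)$. The last term equals $g(1)-q(1)$, so
\begin{equation}\label{eq:transfer}
\dim^{A,x}(\rho)\geq q(1).
\end{equation}

As in \cite{FS}, the direction is also complex when seen from $y$.

\begin{lem}\label{lem:dir}
For $0\leq u\leq1$ we have $\KK(\theta_u\mid y_1)\geq\sigma u$.
\end{lem}

\begin{proof}
The points $x$ and $y$ have the same inner product with $\omega_{\theta+\pi/2}$. So $(y_1,\theta_u)$ locates $x$ in direction $\theta+\pi/2$ on $[0,u]$. Lemma \ref{lem:RW}, with $s=\tau=\sigma$, gives
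\[
\sigma u\leq\II(x_u:(y_1,\theta_u))\leq\II(x_1:y_1)+\KK(\theta_u\mid y_1).
\]
Finally, $\II(x_1:y_1)=0$ by \eqref{eq:hyp}.
\end{proof}

\subsection{Points on a common circle}
Let $0<t<r\leq1$. We call $t$ a \emph{splitting precision for $r$} if
\[
\KK(y_u\mid x_1,\rho_r,y_t)>0\qquad\text{for all }u\in(t,r].
\]
At such a precision we can find many substitutes for $y$ at mutual distance about $2^{-tn}$. A related selection of surrogate points is used in \cite{CCLLMS}. Below, $\arg$ denotes the continuous branch of the argument near $y-x$ with $\arg(y-x)=\theta$.

\begin{lem}\label{lem:copies}
Let $t$ be a splitting precision for $r$, and let $m\in\N$. There are points $z^1,\dots,z^m$ with the following properties, where $\theta^i=\arg(z^i-x)$.
\begin{enumerate}
\item[(i)] $|z^i-y|=O(2^{-tn})$ and $|z^i-x|=\rho+O(2^{-rn})$.
\item[(ii)] $\KK(\theta^i_u\mid x_1)\geq\psi(u)$ for $0\leq u\leq r$.
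\item[(iii)] If $i<j$ and $t<u\leq r$, then $|z^i-z^j|>2^{-un}$ for most $n$.
\item[(iv)] If $i<j$, then $\II(x_1:(z^i_r,z^j_r))\leq P(t,r)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $v=(x_1,\rho_r,y_t)$. Fix a large $n$, and let $N=\lfloor rn\rfloor$ and $W=Q_N(y)$. Consider dyadic squares $Z\subseteq y_t$ of side $2^{-N}$. Write $z$ for the lower left corner of $Z$, and $Z(l)$ for its ancestor of side $2^{-l}$. Let $\Theta_l(Z)$ be an integer within $1$ of $2^l\arg(z-[x]_1)$, produced by a fixed algorithm.

Let $\Omega$ be the set of those $Z$ for which
\[
\big||z-[x]_1|-[\rho]_r\big|\leq4\cdot2^{-N},\qquad K^A(Z\mid y_t)\leq K^A(W\mid y_t),
\]
and, for each multiple $l\in[0,N]$ of $\lceil\sqrt n\rceil$,
\begin{align*}
K^A(Z\mid v,Z(l))&\leq K^A(W\mid v,W(l)),\\
K^A(Z\mid x_1,\Theta_l(Z))&\leq K^A(W\mid x_1,\Theta_l(W)).
\end{align*}
The set $\Omega$ contains $W$, and it can be enumerated from $v$ and $O(\sqrt n\log n)$ further bits. Hence $\log|\Omega|\geq K^A(W\mid v)-o(n)$. By counting, we can choose $Z^1,\dots,Z^m\in\Omega$ in turn so that
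\[
K^A(Z^j\mid v,Z^1,\dots,Z^{j-1})\geq\log|\Omega|.
\]
Let $z^j$ be the corner of $Z^j$. Property (i) is then clear.

Changing a precision by $O(\sqrt n)$ changes complexities by $o(n)$. So in the limit we have, for $i<j$,
\begin{equation}\label{eq:lower}
\KK(z^j_r\mid v)\geq\KK(y_r\mid v),\qquad\KK(z^j_r\mid v,z^i_r)\geq\KK(y_r\mid v),
\end{equation}
the first inequality holding also for $j=1$. Likewise, for all $j$ and all $u\leq r$,
\begin{equation}\label{eq:upper}
\begin{gathered}
\KK(z^j_r\mid y_t)\leq g(r)-g(t),\qquad\KK(z^j_r\mid v,z^j_u)\leq\KK(y_r\mid v,y_u),\\
\KK(z^j_r\mid x_1,\theta^j_u)\leq\KK(y_r\mid x_1,\theta_u).
\end{gathered}
\end{equation}
Each of $(x_1,z^j_r)$ and $(x_1,y_r)$ determines $v$. Therefore
\begin{equation}\label{eq:full}
\KK(z^j_r\mid x_1)=\KK(v\mid x_1)+\KK(z^j_r\mid v)\geq\KK(y_r\mid x_1)=g(r).
\end{equation}
Subtracting the last inequality of \eqref{eq:upper} from \eqref{eq:full} gives (ii).

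For $i<j$ and $t<u\leq r$, \eqref{eq:lower} and \eqref{eq:upper} give
\[
\KK(z^j_u\mid v,z^i_r)\geq\KK(y_r\mid v)-\KK(y_r\mid v,y_u)=\KK(y_u\mid v)>0.
\]
If $|z^i-z^j|\leq2^{-un}$ held for most $n$, the left side would vanish. This proves (iii).

Finally, $\KK(z^i_r,z^j_r)\leq2g(r)-g(t)$ by \eqref{eq:upper}. On the other hand, \eqref{eq:lower} and \eqref{eq:full} give $\KK(z^i_r,z^j_r\mid x_1)\geq g(r)+\KK(y_r\mid v)$. Subtracting and using \eqref{eq:P} proves (iv).
\end{proof}

\subsection{Finding a complex bisector}
We need Theorem \ref{thm:KT} in the following form.

\begin{lem}\label{lem:KT}
Let $\kappa'$ and $k$ be as in Theorem \ref{thm:KT}. For all points $\xi^1,\dots,\xi^k$ of $\R$, all $u\geq0$ and every object $v$,
\[
\max_{i<j}\KK((\xi^i+\xi^j)_u\mid v)\geq\kappa'\min_i\KK(\xi^i_u\mid v).
\]
\end{lem}

\begin{proof}
Fix $n$. Put $a_i=\lfloor2^{\lfloor un\rfloor}\xi^i\rfloor$ and $M=\max_{i<j}K^A(a_i+a_j\mid v)$. It suffices to find an $i$ with $K^A(a_i\mid v)\leq M/\kappa'+O(\log n)$. This is immediate if two of the $a_i$ coincide, so assume they are distinct.

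Enumerate the $k$-tuples of distinct integers whose pairwise sums all have complexity at most $M$ given $v$. Keep a tuple if it shares no entry with a tuple kept earlier. The kept tuples are the rows of a matrix with distinct entries and at most $2^M$ pairwise sums within rows. By Theorem \ref{thm:KT}, there are $O(2^{M/\kappa'})$ of them. Their entries can be enumerated from $v$ and $M$. Whether or not $(a_1,\dots,a_k)$ is kept, some $a_i$ is among these entries, and the claim follows.
\end{proof}

\begin{lem}\label{lem:bisector}
Let $t$ be a splitting precision for $r$, let $\kappa'\in(0,\kappa)$, and let $\ve>0$. There are an object $w$ and a point $\varphi$ of $\R$ such that
\begin{enumerate}
\item[(i)] $\II(x_1:w)\leq P(t,r)$;
\item[(ii)] $w$ locates $x$ in direction $\varphi$ on $[0,r-t]$;
\item[(iii)] $\KK(\varphi_u\mid x_1)\geq\sigma u$ for $0\leq u\leq t$;
\item[(iv)] $\KK(\varphi_u\mid x_1)\geq(1-\kappa')\psi(t)+\kappa'\sigma u-\ve$ for $t\leq u\leq r$.
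\end{enumerate}
\end{lem}

\begin{proof}
Let $U\subseteq[t,r]$ be a finite set containing $t$ and $r$, with gaps at most $\ve$. Let $k$ be as in Theorem \ref{thm:KT}. By Ramsey's theorem, there is an $m$ such that every coloring of the pairs from $\{1,\dots,m\}$ by elements of $U$ has a monochromatic set of size $k$. Take $z^1,\dots,z^m$ from Lemma \ref{lem:copies}.

Since $\theta^i=\theta+O(2^{-tn})$, the objects $\theta^i_t$ and $\theta_t$ determine each other. Lemma \ref{lem:copies}(ii) then gives $\KK(\theta^i_u\mid x_1,\theta_t)\geq\psi(u)-\psi(t)$ for $u\in U$. We claim that some pair $i<j$ satisfies
\begin{equation}\label{eq:goodpair}
\KK((\theta^i+\theta^j)_u\mid x_1,\theta_t)\geq\kappa'(\psi(u)-\psi(t))\qquad\text{for all }u\in U.
\end{equation}
If not, color each pair by a value of $u$ at which it fails. A monochromatic set of size $k$ contradicts Lemma \ref{lem:KT}.

For this pair put $w=(z^i_r,z^j_r)$ and $\varphi=(\theta^i+\theta^j+\pi)/2$. Property (i) is Lemma \ref{lem:copies}(iv). For $u\leq t$ the objects $\varphi_u$ and $\theta_u$ determine each other, which gives (iii). For $u\in U$, \eqref{eq:goodpair} gives
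\[
\KK(\varphi_u\mid x_1)=\psi(t)+\KK(\varphi_u\mid x_1,\theta_t)\geq(1-\kappa')\psi(t)+\kappa'\sigma u.
\]
Rounding a general $u$ down to $U$ proves (iv).

For (ii), put $\hat z^i=x+\rho\,\omega_{\theta^i}$ and $\hat z^j=x+\rho\,\omega_{\theta^j}$. These points are within $O(2^{-rn})$ of $z^i$ and $z^j$. The chord $\hat z^i-\hat z^j$ is parallel to $\omega_\varphi$, and
\[
\langle x,\omega_\varphi\rangle=\tfrac12\langle\hat z^i+\hat z^j,\omega_\varphi\rangle.
\]
Let $t<u<r$. By Lemma \ref{lem:copies}(iii), the chord has length at least $2^{-un-1}$ for most $n$. So, after a choice of sign, $w$ gives both $\omega_\varphi$ and $\langle x,\omega_\varphi\rangle$ to within $O(2^{-(r-u)n})$. Thus $w$ determines $\varphi_{r-u}$ and $\langle x,\omega_\varphi\rangle_{r-u}$. Let $u$ decrease to $t$ and use \eqref{eq:lip}.
\end{proof}

\subsection{Growth after a splitting precision}
We now apply the results of the previous section. Write $a_+=\max\{a,0\}$.

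\begin{prop}\label{prop:growth}
Let $t$ be a splitting precision for $r$, and put $R=r-t$.
\begin{enumerate}
\item[(a)] We have $P(t,r)\geq\sigma R-\beta\,(\sigma R-\psi(t))_+$.
\item[(b)] If $D=(1+\lambda)\sigma$ with $0\leq\lambda\leq1$, and $R\leq(2+\lambda)t$, then
\[
P(t,r)\geq\left(1-\frac{\lambda}{2+\lambda}\right)\sigma R.
\]
\item[(c)] If $t\geq r/2$, then for every $c\in[0,\sigma]$,
\[
(2-c)P(t,r)\geq cR+(1-c)(g(r)-g(t)).
\]
\end{enumerate}
\end{prop}

Part (b) is a version of the projection theorem of \cite{FS}. It is needed only when $D$ is close to $\sigma$.

\begin{proof}
Take $w$ and $\varphi$ from Lemma \ref{lem:bisector}, so that $P(t,r)\geq\II(x_R:w)$.

(a) Put
\[
s=\min\left\{\sigma,\ \kappa'\sigma+(1-\kappa')\frac{\psi(t)}R\right\}-\frac\ve t,
\]
which is positive when $\ve$ is small. By parts (iii) and (iv) of Lemma \ref{lem:bisector}, $\KK(\varphi_u\mid x_R)\geq su$ for all $u\leq R$. Lemma \ref{lem:RW}, applied on $[0,R]$ with $\tau=\sigma$, gives $P(t,r)\geq\frac12(s+\sigma)R$. As $\ve\to0$ and $\kappa'\to\kappa$, the product $sR$ tends to $\sigma R-2\beta(\sigma R-\psi(t))_+$. This proves (a).

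(b) Put $l=R/(2+\lambda)$, so that $l\leq t$ and $2l\leq R\leq3l$. The function $F(u)=\KK(x_u)-\sigma u$ satisfies $0\leq F(u)\leq\lambda\sigma u$. Define the \emph{loss} of an interval $[a,b]\subseteq[0,R]$ to be $\sigma(b-a)-\II(x_b:w\mid x_a)$. Losses add, by \eqref{eq:add}, and we must show that $[0,R]$ has loss at most $\lambda\sigma l$.

The loss of $[a,b]$ is always at most $\sigma(b-a)$. If $b-a\leq l$, it is also at most $F(a)-\min_{[a,b]}F$, by Lemma \ref{lem:bisector}(iii) and Theorem \ref{thm:proj}.

Let $a$ minimize $F$ on $[l,2l]$, and let $b$ minimize $F$ on $[a,\min\{a+l,R\}]$. If $b\geq R-l$, cut $[0,R]$ at $l$, $a$ and $b$. Each piece has length at most $l$, and the total loss is at most
\[
0+(F(l)-F(a))+(F(a)-F(b))+F(b)=F(l)\leq\lambda\sigma l.
\]
If $b<R-l$, then $a+l<R$ and $b\in[l,2l]$. Hence $F(a)\leq F(b)$, so $a$ minimizes $F$ on $[a,a+l]$. Cut $[0,R]$ at $a-l$, $a$ and $a+l$. The total loss is at most
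\[
0+\lambda\sigma(a-l)+0+\sigma(R-a-l)\leq\sigma(R-2l)=\lambda\sigma l.
\]

(c) Let $r'\in(t,r]$. Since $\rho_r$ determines $\rho_{r'}$, the precision $t$ is also splitting for $r'$. Moreover $\psi(t)\geq\sigma t\geq\sigma(r'-t)$. By \eqref{eq:P} and part (a),
\[
g(r')-g(t)\geq P(t,r')\geq\sigma(r'-t).
\]
Thus $g(u)-\sigma u$ attains its minimum over $[t,r]$ at $t$.

Next, $(x_1,\rho_r)$ locates $y$ in direction $\theta$ on $[t,r]$. Indeed, $(x_1,y_t)$ determines $\theta_t$, and hence $\theta_R$. Also $2t\geq r$, and Taylor's theorem gives
\[
\langle y-[y]_t,\omega_\theta\rangle=\rho-\big|[y]_t-x\big|+O(2^{-2tn}).
\]
By Lemma \ref{lem:dir}, Theorem \ref{thm:proj} applies. With $G=g(r)-g(t)$, it gives, by \eqref{eq:P},
\[
P(t,r)\geq\sigma R+\frac{1-\sigma}{2-\sigma}(G-\sigma R)=R-\frac{1-\sigma}{2-\sigma}(2R-G).
\]
Now $G\leq2R$ and $\frac{1-\sigma}{2-\sigma}\leq\frac{1-c}{2-c}$. So $P(t,r)\geq R-\frac{1-c}{2-c}(2R-G)$, which is the required inequality.
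\end{proof}

\subsection{Main effective theorem}
The two parts of the next result are the pointwise forms of Theorems \ref{thm:main} and \ref{thm:large}.

\begin{thm}\label{thm:eff}
Let $0<\sigma<1$ and $D\geq\sigma$. Suppose that $x\neq y$ and $A$ satisfy \textup{(C1)--(C3)}.
\begin{enumerate}
\item[(i)] We have $\dim^{A,x}(|x-y|)\geq B(\sigma,D)$.
\item[(ii)] Suppose also that $\dim^A(y)\geq\tau$, where $\sigma\leq\tau<2$, and that $c\in[0,\sigma]$ satisfies
\begin{equation}\label{eq:c}
\sigma-c\geq\beta\left(\sigma-\frac{\tau-c}{2-\tau}\right).
\end{equation}
Then $\dim^{A,x}(|x-y|)\geq\dfrac{c+(1-c)\tau}{2-c}$.
\end{enumerate}
\end{thm}

\begin{proof}
For (i), define $\lambda$ and $\gamma$ as in Theorem \ref{thm:main} with $\sigma$ in place of $d$. Set $\tau=\sigma$ and $c=(1-\gamma)\sigma$, so that $B(\sigma,D)=\frac{c+(1-c)\tau}{2-c}$. In both parts we have $g(u)\geq\tau u$. By \eqref{eq:transfer}, it therefore suffices to prove that the continuous function
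\[
\Phi(u)=(2-c)q(u)-cu-(1-c)g(u)
\]
is nonnegative on $[0,1]$.

Suppose it is not, and let $r$ be the least point at which $\Phi$ attains its minimum. Then $\Phi(r)<0=\Phi(0)$, and $\Phi(u)>\Phi(r)$ for all $u<r$. By \eqref{eq:qP},
\begin{equation}\label{eq:bad}
(2-c)P(u,r)<c(r-u)+(1-c)(g(r)-g(u))\qquad(0\leq u<r).
\end{equation}

Consider the continuous nondecreasing function $h(u)=\KK(y_u\mid x_1,\rho_r)$ on $[0,r]$. Put $H=h(r)=g(r)-q(r)$. The inequality $\Phi(r)<0$ says that
\begin{equation}\label{eq:H}
(2-c)H>g(r)-cr\geq(\tau-c)r.
\end{equation}
In particular $H>0$. Let $t\in(0,r]$ be least with $h(t)=H$. For $0<\eta<H$, let $t_\eta$ be the largest $u$ with $h(u)=\eta$. Then $t_\eta$ is a splitting precision for $r$, and $t_\eta$ increases to $t$ as $\eta$ increases to $H$.

By \eqref{eq:bad} and Proposition \ref{prop:growth}(c), every $t_\eta$ is less than $r/2$. Hence $t\leq r/2$. Put $R=r-t$. Since $h(t)=h(r)$, identity \eqref{eq:P} gives $P(t,r)=g(r)-g(t)$. So \eqref{eq:bad} at $u=t$ becomes
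\begin{equation}\label{eq:small}
P(t,r)=g(r)-g(t)<cR.
\end{equation}
Proposition \ref{prop:growth}(a) holds at each $t_\eta$, and by continuity it holds at $t$. Together with \eqref{eq:small}, it yields
\begin{equation}\label{eq:key}
\beta\,(\sigma R-\psi(t))_+>(\sigma-c)R.
\end{equation}

We next bound $\psi(t)$ and $t$ from below. The triple $(x_1,\rho_r,\theta_t)$ determines $y_t$, so $H\leq\psi(t)\leq t$. Thus $r\geq R+H$, and \eqref{eq:H} gives
\begin{equation}\label{eq:psi}
(2-\tau)\psi(t)\geq(2-\tau)H>(\tau-c)R.
\end{equation}
Also $g(r)-g(t)\geq\sigma r-Dt=\sigma R-(D-\sigma)t$, so \eqref{eq:small} gives
\begin{equation}\label{eq:t}
(D-\sigma)t>(\sigma-c)R.
\end{equation}

In part (ii), \eqref{eq:c} and \eqref{eq:psi} contradict \eqref{eq:key}, and we are done.

In part (i), we have $\tau-c=\sigma-c=\gamma\sigma$. Since $\psi(t)\geq\sigma t$, inequalities \eqref{eq:psi} and \eqref{eq:t} together give $\lambda\psi(t)>\gamma\sigma R$. In particular $\lambda>0$. If $\gamma=\frac{\beta\lambda}{\beta+\lambda}$, then
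\[
\beta\,(\sigma R-\psi(t))_+\leq\beta\left(1-\frac\gamma\lambda\right)\sigma R=\gamma\sigma R,
\]
which contradicts \eqref{eq:key}.

Otherwise $\gamma=\frac\lambda{2+\lambda}<\beta<\frac13$. Then $\lambda<1$, so $\lambda=D/\sigma-1$, and \eqref{eq:t} says that $R<(2+\lambda)t$. Proposition \ref{prop:growth}(b) therefore applies at $t_\eta$ when $\eta$ is close to $H$. In the limit it gives $P(t,r)\geq(1-\gamma)\sigma R=cR$, which contradicts \eqref{eq:small}.
\end{proof}

\section{Reduction to the classical bounds}

It remains to find points satisfying (C1)--(C3). We follow the reduction in \cite{FS}. A measure $\nu$ is \emph{$s$-Frostman} if $\nu(B(z,\delta))\leq C\delta^s$ for some $C$ and all balls. An analytic set of Hausdorff dimension greater than $s$ contains the compact support of an $s$-Frostman probability measure. We use the radial projection theorem in the following form, which is a special case of the statement used in \cite[Section 5]{FS}.

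\begin{thm}[Orponen, Shmerkin and Wang \cite{OSW}]\label{thm:OSW}
Let $0<\sigma<s\leq1$. Let $\mu$ and $\nu$ be $s$-Frostman probability measures on $\R^2$ which have disjoint compact supports $X$ and $Y$ and give every line measure zero. Then there are $C>0$ and a Borel set $G\subseteq X\times Y$ with $(\mu\times\nu)(G)>0$ such that
\[
\nu(T\cap G_x)\leq C\delta^\sigma
\]
for all $x\in X$, all $\delta>0$ and all $\delta$-tubes $T$ containing $x$. Here $G_x=\{y:(x,y)\in G\}$.
\end{thm}

\begin{lem}\label{lem:points}
In the setting of Theorem \ref{thm:OSW}, suppose that $\dim_P(X\cup Y)\leq D$ and that $\nu$ is $\tau$-Frostman, where $\tau\geq\sigma$. Then there are $x\in X$, $y\in Y$ and an oracle $A$ satisfying \textup{(C1)--(C3)}, such that
\[
\dim^A(y)\geq\tau\qquad\text{and}\qquad\dim_H(\Delta_xY)\geq\dim^{A,x}(|x-y|).
\]
\end{lem}

\begin{proof}
Let $m$ be any finite Borel measure and $A'$ any oracle. By the counting inequality, the dyadic cubes $Q$ of side $2^{-n}$ with $m(Q)<n^{-2}2^{-K^{A'}(Q)}$ have total measure at most $n^{-2}$. So by the Borel--Cantelli lemma, $m$-almost every $z$ satisfies
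\begin{equation}\label{eq:BC}
K_n^{A'}(z)\geq-\log m(Q_n(z))-2\log n\qquad\text{for all large }n.
\end{equation}

Let $A$ be a packing oracle for $X\cup Y$, relative to which $Y$ is effectively compact and the $\nu$-measures of dyadic squares are uniformly computable. The coding theorem \cite{LV} gives
\begin{equation}\label{eq:code}
K_n^A(y)\leq-\log\nu(Q_n(y))+O(\log n).
\end{equation}
By \eqref{eq:BC} for $\mu$ and Fubini's theorem, there is an $x\in X$ with $\dim^A(x)\geq\sigma$ and $\nu(G_x)>0$.

Apply \eqref{eq:BC} to $\nu$ with the oracle $(A,x)$. For $\nu$-almost every $y$ it gives $\dim^A(y)\geq\tau$ and, with \eqref{eq:code}, condition (C3). By Theorem \ref{thm:OSW}, the image of $\nu|_{G_x}$ under the map taking $y$ to the angle of $y-x$ is $\sigma$-Frostman. Applying \eqref{eq:BC} to this image, again with the oracle $(A,x)$, gives (C2) for $\nu$-almost every $y\in G_x$.

Fix a $y$ with all these properties. The upper bounds in (C1) hold because $A$ is a packing oracle, and the last assertion is \eqref{eq:pts}.
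\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $0<\sigma<s<d$, and take an $s$-Frostman probability measure with compact support in $E$. Suppose first that it gives positive measure to a line $\ell$. Then $\dim_H(E\cap\ell)\geq s$, so every $x\in E\cap\ell$ satisfies $\dim_H(\Delta_xE)\geq s\geq B(\sigma,D)$.

Otherwise, let $\mu$ and $\nu$ be its normalized restrictions to two disjoint closed balls of positive measure. Lemma \ref{lem:points} and Theorem \ref{thm:eff}(i) give an $x\in E$ with $\dim_H(\Delta_xE)\geq B(\sigma,D)$.

The function $B(\sigma,D)$ is continuous in $\sigma$, so the theorem follows on letting $\sigma$ increase to $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large}]
Fix $\tau\in(1,d)$ and a compact set $Y\subseteq E$ supporting a $\tau$-Frostman probability measure. Fix $p$ with $0<p<1-\frac\beta{1+2\beta}(3-2\tau)$. Let
\[
Z=\{x\in\R^2:\mathcal H^p_\infty(\Delta_xY)=0\},
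\]
where $\mathcal H^p_\infty$ is Hausdorff content. By taking a countable union over rational $\tau$ and $p$, it suffices to show that $\dim_H(Z)\leq1$.

The compact set $\Delta_xY$ varies continuously with $x$, so its content is upper semicontinuous in $x$. Hence $Z$ is Borel. Suppose that $\dim_H(Z)>1$. Then $Z$ contains the compact support of a Frostman probability measure $\mu$ of exponent greater than one. Let $\nu$ be the $\tau$-Frostman measure on $Y$. Both measures vanish on lines and are $1$-Frostman. After restricting and normalizing them, we may assume that their supports are disjoint.

Put
\[
c_0=1-\frac{\beta(3-2\tau)}{2-\tau+\beta}\in(0,1).
\]
This value gives equality in \eqref{eq:c} when $\sigma=1$, and
\[
\frac{c_0+(1-c_0)\tau}{2-c_0}=1-\frac{\beta}{1+2\beta}(3-2\tau)>p.
\]
Choose $c\in(0,c_0)$ with $\frac{c+(1-c)\tau}{2-c}>p$. For this $c$, inequality \eqref{eq:c} is strict at $\sigma=1$, so it holds for some $\sigma\in(c,1)$. Lemma \ref{lem:points}, with $s=1$ and $D=2$, and Theorem \ref{thm:eff}(ii) now give an $x\in Z$ with $\dim_H(\Delta_xY)>p$. This contradicts the definition of $Z$.
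\end{proof}

\end{document}
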